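# The dihedral angles of arithmetic hyperbolic Coxeter polytopes in dimension at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compact Coxeter polytopes in $\mathbb H^4$ with dihedral angles $\pi/14$ and $\pi/18$. The smallest angle previously known in dimension at least four was $\pi/12$. We then show that $\pi/18$ is optimal for arithmetic polytopes: in dimensions $n\ge4$, the angles $\pi/m$ that occur are exactly those with $\varphi(m)\le6$. The proof also lowers the bound on the degree of the ground field in these dimensions from $25$ to $6$.

## 1. Introduction

A Coxeter polytope in $\mathbb H^n$ is a convex polytope of finite volume whose dihedral angles have the form $\pi/m$. It is *arithmetic* if its reflection group is arithmetic. For $n\le3$ every $m$ occurs. For $n\ge4$, the best previous results known to me are the following.

* Ma and Zheng [MZ, Theorem 1.1], and independently Burcroff [Bu], found all $348$ compact Coxeter $4$-polytopes with eight facets. Ma and Zheng's theorem records the first occurrences of $\pi/7$ and $\pi/12$, the latter being the smallest angle known for $n\ge4$. The classification of compact $n$-polytopes with $n+4$ facets has since been completed by Mcleod [Mc].
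* Bredon [Br] proved that $m\le6$ when $n\ge32$.
* The ground field of an arithmetic reflection group has degree at most $25$ (Nikulin [N]; see [BL] for the statement in all dimensions). This field contains $\cos(2\pi/m)$, so $\varphi(m)\le50$ for arithmetic polytopes. Here $\varphi$ is Euler's function.

We prove three results.

**Theorem A.** *There are compact arithmetic Coxeter polytopes $P_{14},P_{18}\subset\mathbb H^4$, with nine and ten facets, whose sets of dihedral angles are respectively*
$$\{\pi/2,\ \pi/3,\ \pi/7,\ \pi/14\}\quad\text{and}\quad\{\pi/2,\ \pi/3,\ \pi/9,\ \pi/18\}.$$

By [MZ] and the earlier classifications cited there, nine is the least number of facets of a compact Coxeter $4$-polytope with an angle smaller than $\pi/12$.

**Theorem B.** *For an integer $m\ge2$ the following are equivalent.*

1. *Some arithmetic Coxeter polytope in some $\mathbb H^n$, $n\ge4$, has a dihedral angle $\pi/m$.*
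2. *Some compact arithmetic Coxeter polytope in $\mathbb H^4$ has a dihedral angle $\pi/m$.*
3. *$\varphi(m)\le6$, that is, $m\in\{2,3,4,5,6,7,8,9,10,12,14,18\}$.*

**Theorem C.** *The ground field of an arithmetic Coxeter polytope in $\mathbb H^n$, $n\ge4$, has degree at most $6$.*

Theorems B and C place no restriction on the number of facets. We prove no bound for nonarithmetic polytopes.

Section 2 gives the examples, which were found by Vinberg's algorithm. The remaining sections bound the density of mirrors by Siegel's formula and compare the result with two isoperimetric inequalities. A comparison of the volume of the mirrors with the total volume was used for forms of signature $(2,n)$ by S. Ma [Ma].

## 2. The polytopes

We normalize facet normals by $\langle e,e\rangle=2$ and use the following results of Vinberg [V1, V2].

**(V1)** Suppose finitely many such vectors span $\mathbb R^{4,1}$ and have an indecomposable Gram matrix, each off-diagonal entry of which is $-2\cos(\pi/m_{ij})$ or less than $-2$. Then they define a Coxeter polyhedron, possibly of infinite volume. Its faces correspond to the *elliptic* subsets, those with positive definite Gram matrix.

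**(V2)** The polyhedron is compact if there is a nonempty list of elliptic $4$-subsets such that each $3$-subset of a member lies in exactly two members. Indeed, every edge leaving a listed vertex then ends at a listed vertex.

**(V3)** Let $k$ be the field generated by the cyclic products of the Gram matrix of a compact Coxeter polytope. Suppose the entries are totally real algebraic integers, and every embedding that is nontrivial on $k$ makes the matrix positive semidefinite. Then the polytope is arithmetic, with ground field $k$.

For $m\ge2$ and $l\ge7$, put $\gamma=2\cos(\pi/m)$ and $c=2\cos(\pi/l)$. Take a basis $e_1,\dots,e_5$ with Gram matrix
$$\begin{pmatrix}2&-\gamma\\-\gamma&2\end{pmatrix}\oplus\begin{pmatrix}2&-c&0\\-c&2&-1\\0&-1&2\end{pmatrix}.\tag{1}$$
Its signature is $(4,1)$ because $c^2>3$. Write $v=[v_1,\dots,v_5]$ for the vector with $\langle v,e_i\rangle=-v_i$. Inverting (1) gives
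$$\langle v,w\rangle=\frac{2v_1w_1+\gamma(v_1w_2+v_2w_1)+2v_2w_2}{4-\gamma^2}-\frac{(v_3,v_4,v_5)}{2(c^2-3)}\begin{pmatrix}3&2c&c\\2c&4&2\\c&2&4-c^2\end{pmatrix}\begin{pmatrix}w_3\\w_4\\w_5\end{pmatrix}.\tag{2}$$
Below, $x=2v_1+\gamma v_2$. A string of digits denotes a set of indices. Pairs omitted from a diagram are orthogonal.

### 2.1. The polytope $P_{18}$

Let $(m,l)=(18,9)$, so $c^3=3c+1$ and $\gamma^2=c+2$. Put $g=c+1$ and $h=c^2-1$. Then
$$(4-\gamma^2)^{-1}=g^2,\qquad(c^2-3)^{-1}=c,\qquad gh=c\gamma^2=g^2-1.$$
Define four vectors as follows. The second column is (2), simplified.

| Vector | Inner product with $v$ |
|---|---|
| $e_6=[1,0,1,0,h]$ | $g^2x-c\gamma^2v_3-g^2v_4-gv_5$ |
| $e_7=[0,1,0,\gamma,0]$ | $g^2(\gamma v_1+2v_2)-c\gamma(cv_3+2v_4+v_5)$ |
| $e_8=[c,0,\gamma^2,0,1]$ | $c\,(g^2x-(2c+3)v_3-g^2v_4-\gamma^2v_5)$ |
| $e_9=[1,0,0,0,2g]$ | $g^2x-cg\,(cv_3+2v_4+(4-c^2)v_5)$ |

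Substitution shows that all four have square $2$. They are mutually orthogonal, except that
$$\langle e_7,e_9\rangle=-\gamma h,\qquad\langle e_8,e_9\rangle=-2cg.$$
The permutation $(14)(27)(38)(56)$ preserves the Gram matrix of $e_1,\dots,e_8$, so it defines an isometry $\sigma$. Put
$$e_0=\sigma e_9=[0,\gamma h,2cg,1,0].$$
The last row of the table gives $\langle e_9,e_0\rangle=-(5c^2+10c+3)$. The ten vectors therefore have this diagram:

| Angle | Pairs |
|---|---|
| $\pi/18$ | 12, 47 |
| $\pi/9$ | 34, 18 |
| $\pi/3$ | 45, 16, 36, 58, 27, 19, 40 |
| disjoint (product $<-2$) | 56, 38, 59, 60, 79, 20, 89, 30, 90 |

The following $26$ sets satisfy (V2). Their components have type $A_j$ or $I_2(j)$, and the second row is the image of the first under $\sigma$.

```
1234 1235 1245 1349 2349 1369 1469 2369 2469 1357 2357 1367 2367
1478 4678 1467 1480 1780 4580 1450 5780 1570 2468 2678 2458 2578
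```

This gives a compact Coxeter polytope $P_{18}$.

### 2.2. The polytope $P_{14}$

Let $(m,l)=(14,7)$, so $c^3=c^2+2c-1$ and $\gamma^2=c+2$. Put $h=c^2-1$ and $\lambda=ch$. Then
$$(c^2-3)^{-1}=\lambda,\qquad(4-\gamma^2)^{-1}=h^2=\lambda+1,\qquad\gamma^2\lambda=\lambda^2-1,$$
and $p:=\lambda^3-3\lambda^2-4\lambda-1$ vanishes. Define
$$e_6=[1,0,0,1,0],\qquad e_7=[c,0,0,0,2h],$$
$$e_8=[0,2\lambda,0,\gamma,2\gamma\lambda],\qquad e_9=[1,2\gamma\lambda,2h,0,2\lambda^2].$$
With $y=\lambda(cv_3+2v_4)$, formula (2) gives
$$\langle v,e_6\rangle=(\lambda+1)x-y-\lambda v_5,\qquad\langle v,e_7\rangle=h(\lambda x-y-(\lambda-1)v_5).$$
Both $e_8$ and $e_9$ satisfy $x=y=v_5$. Moreover,
$$\langle e_8,e_8\rangle=2-2\lambda p,\quad\langle e_8,e_9\rangle=-2\gamma\lambda p,\quad\langle e_9,e_9\rangle=2-2(\lambda^2-2)p.$$
Hence $e_6,\dots,e_9$ are mutually orthogonal and have square $2$. The diagram is:

| Angle | Pairs |
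|---|---|
| $\pi/14$ | 12, 48 |
| $\pi/7$ | 34, 17 |
| $\pi/3$ | 45, 19, 16, 46 |
| disjoint | 57, 39, 28, 58, 29, 59 |

The following $21$ sets satisfy (V2), giving a compact Coxeter polytope $P_{14}$.

```
1234 1235 1245 1356 2356 1456 2456 2347 2367 2467 1347
1478 4789 1489 4679 6789 1469 1689 1378 3678 1368
```

### 2.3. Three known polytopes

For Theorem B we also need two of Esselmann's polytopes [E] and one polytope from [MZ]. We give coordinates in order to check arithmeticity.

For $P_8$, take $(m,l)=(8,8)$ and $e_6=[1,0,0,0,\sqrt2]$. For $P_{10}$, take $(m,l)=(2,10)$ and $e_6=[\sqrt2,\frac{1+\sqrt5}2,0,0,1]$. In both cases $\langle e_6,e_6\rangle=2$, and the nine unions of a pair from $126$ with a pair from $345$ satisfy (V2). These polytopes supply the angles $\pi/4,\pi/5,\pi/8,\pi/10$.

For $P_{12}$, take $(m,l)=(12,12)$ and
$$e_6=[1,0,0,\sqrt2,0],\quad e_7=[0,\sqrt2,1,0,\sqrt3\gamma],\quad e_8=[0,1,0,0,2\sqrt2\gamma].$$
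These have square $2$ and are mutually orthogonal, except that $\langle e_6,e_8\rangle=-\sqrt3\gamma$. A list satisfying (V2) is

```
1235 1245 1356 2356 1456 2456 1467 1234 1367 2467
1348 2348 1378 1478 2378 2478 2367
```

Facets $1$ and $6$ of $P_{12}$ meet at angle $\pi/3$. Their other angles are $\pi/2$, $\pi/4$ and $\pi/12$. So the six copies of $P_{12}$ around the face $16$ form a compact Coxeter polytope $P_6$ with an angle $\pi/6$. Its group has index six in that of $P_{12}$.

### 2.4. Arithmeticity

All the Gram entries above are totally real algebraic integers. The cyclic products generate $k=\mathbb Q(c^2)$. For $P_8$ and $P_{10}$ this holds because the diagrams are trees. In the other cases, every entry lies in $k$ after multiplying certain vectors by $\gamma$: the vectors $e_2,e_7$ for $P_{18}$, the vectors $e_2,e_8$ for $P_{14}$, and the vectors $e_2,e_4,e_5,e_8$ for $P_{12}$.

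For $l=7,8,9,10,12$, every conjugate of $c^2$ other than itself is less than $3$. So an embedding that is nontrivial on $k$ makes (1) positive definite. The full conjugate Gram matrix has rank five and is therefore positive semidefinite. By (V3) these five polytopes are arithmetic, and hence so is $P_6$.

This proves Theorem A and the implication (3)$\Rightarrow$(2) of Theorem B. The implication (2)$\Rightarrow$(1) is trivial.

## 3. Two isoperimetric inequalities

For a compact convex polytope $P\subset\mathbb H^n$, let $\mathrm{Vol}$ be its volume and $A$ the area of its boundary. Put
$$S=\sum_R(\pi-\theta_R)\operatorname{vol}(R),$$
where $R$ runs over the faces of codimension two and $\theta_R$ is the dihedral angle. The next lemma is a case of the inequalities of Gallego and Solanes [GS]. We include a direct proof.

**Lemma 1.** *We have $A>(n-1)\mathrm{Vol}$. If $n=4$, then $S>2A+3\,\mathrm{Vol}$.*

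*Proof.* Let $\varrho$ be the distance from an interior point and $\xi=\nabla\varrho$. Then $\nabla_Y\xi=\coth\varrho\,(Y-\langle Y,\xi\rangle\xi)$. On a facet with outward unit normal $\nu$, put $x=\langle\xi,\nu\rangle\in(0,1]$. The divergence theorem gives
$$(n-1)\mathrm{Vol}<\int_{\partial P}x\le A.$$

Now let $n=4$. The function $f(x)=\arccos(x)/\sqrt{1-x^2}$ is smooth and decreasing on $[0,1]$. It satisfies $f\ge1$ and $(1-x^2)f'=xf-1$. The tangential part $\xi^T$ of $\xi$ on a facet satisfies
$$\operatorname{div}\xi^T=(2+x^2)\coth\varrho,\qquad\xi^T(x)=-x(1-x^2)\coth\varrho.$$
Thus $\operatorname{div}(f(x)\xi^T)=(2f+x)\coth\varrho>2+x$. The total flux of $f(x)\xi^T$ out of all the facets therefore exceeds $2A+3\,\mathrm{Vol}$.

At a point of a $2$-face $R$, let $a\le1$ be the length of the projection of $\xi$ to the normal plane. Measured from this projection, the two facet normals have angles $\theta_1<\theta_2$ in $(-\pi/2,\pi/2)$, with $\theta_2-\theta_1=\pi-\theta_R$. The two fluxes add up to $F(\theta_2)-F(\theta_1)$, where $F(\theta)=f(a\cos\theta)\,a\sin\theta$. Writing $x=a\cos\theta$,
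$$F'=xf-(a^2-x^2)f'\le xf-(1-x^2)f'=1.$$
So the total flux is at most $S$. ∎

## 4. Siegel's formula

Let $k\ne\mathbb Q$ be a totally real field of degree $d$ and discriminant $D$. Let $(V,Q)$ be a quadratic space over $k$ of dimension $N=n+1$, of signature $(n,1)$ at one real place and positive definite at the others. Put $B(x,y)=Q(x+y)-Q(x)-Q(y)$. All determinants refer to $B$. Write $\omega_j=\operatorname{vol}(S^j)$.

For a finite prime $\mathfrak p$, write $\mathfrak o$ for the completed valuation ring, $\varpi$ for a uniformizer and $q=|\varpi|^{-1}$ for the norm. Let $C$ be a coset of a lattice $K\subset V_{\mathfrak p}$, and let $t\ne0$. Define
$$\beta(C,t)=\lim_{j\to\infty}q^j\operatorname{Prob}_{x\in C}\bigl(Q(x)-t\in\mathfrak p^j\bigr),\qquad\alpha(C,t)=|t|^{1-N/2}\,|\det K|^{1/2}\,\beta(C,t).$$
The number $\alpha$ is unchanged by $(Q,t)\mapsto(aQ,at)$ and by $(C,t)\mapsto(aC,a^2t)$.

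The *density* of a family of hyperplanes invariant under a cocompact lattice is its area in a fundamental domain, divided by the volume of that domain. We use Siegel's formula in the following form.

**Proposition 2.** *Let $n\ge3$ and let $t\in k$ be totally positive. For each $\mathfrak p$ let $C_{\mathfrak p}$ be a coset of a lattice, equal for almost all $\mathfrak p$ to the completion of a fixed global lattice. Consider the hyperplanes $v^\perp$, indexed by the vectors $v\in V$ with $Q(v)=t$ and $v\in C_{\mathfrak p}$ for all $\mathfrak p$. This family has density at most*
$$\frac{\omega_{n-1}}{\omega_n}\bigl(2^{(n-1)/2}\omega_n\bigr)^dD^{-n/2}\prod_{\mathfrak p}\alpha(C_{\mathfrak p},t).$$

*Proof.* We may assume that $Y=\{Q=t\}$ has a rational point $v_0$, and we then prove equality. The group $G=\mathrm{Spin}(V)$ and the stabilizer $\mathrm{Spin}(v_0^\perp)$ have Tamagawa number one [We]. The spaces $V$ and $v_0^\perp$ have the same spinor norms, locally and globally [OM, 91:6, 101:8]. With Witt's theorem, and its integral version at almost all primes, this shows that $G(k)$ and $G(\mathbb A)$ are transitive on $Y(k)$ and $Y(\mathbb A)$. Unfolding gives
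$$\int_{G(k)\backslash G(\mathbb A)}\sum_{v\in Y(k)}\Phi(g^{-1}v)\,dg=\int_{Y(\mathbb A)}\Phi.$$
The measure on the right is $D^{-n/2}$ times the product of the local measures $|\det B|^{1/2}\,|dx/dQ|$.

Fix a ball $U\subset\mathbb H^n$. Take $\Phi$ to be the product of $\operatorname{area}(v^\perp\cap U)/\operatorname{vol}(U)$ and the indicator functions of the $C_{\mathfrak p}$. By strong approximation for $G$, the left side is the required density.

At a real place, the local measure is $(2t)^{(n-1)/2}$ times the standard measure on the unit sphere or the unit de Sitter space. The corresponding standard integral is $\omega_n$ at a definite place. At the indefinite place it is $\omega_{n-1}$, by Crofton's formula. A finite place contributes $|\det K|^{1/2}\beta(C_{\mathfrak p},t)$. The product formula for $t$ finishes the proof. ∎

## 5. Local estimates

Fix $\mathfrak p$. Call a lattice $L$ *integral* if $Q(L)\subset\mathfrak o$, and put
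$$\operatorname{rad}(L,Q)=\{x\in L:Q(x)\in\mathfrak p,\ B(x,L)\subset\mathfrak p\}.$$
This is a lattice containing $\varpi L$. Let $r=\dim L/\operatorname{rad}(L,Q)$. The bilinear form on this quotient is nondegenerate unless $q$ is even and $r$ is odd. In that case its kernel is a line on which $Q$ is nonzero.

Suppose $r>0$, and either $q$ is odd or $r$ is even. Hensel's lemma and the usual point count on a finite quadric give, for a unit $t$,
$$\beta(L,t)=1\pm q^{-\lfloor r/2\rfloor}.\tag{3}$$
For odd $r$, the sign changes when $t$ is multiplied by a nonsquare unit.

**Lemma 3.** *Suppose an integral lattice $K$ has an orthogonal summand $K_0\perp K_1$, with $B$ unimodular on $K_0$ and $B/\varpi$ unimodular on $K_1$. Suppose their ranks satisfy $n_0+n_1\ge4$. Let $F$ be $Q$ plus an $\mathfrak o$-valued affine function on $K$. Then the probability density of $F$ is at most $1+q^{1-n_0/2}$. If $F$ is equidistributed modulo $\mathfrak p$, it is at most $1+q^{-n_0/2}$.*

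*Proof.* For $j\ge1$ there are $(q-1)q^{j-1}$ additive characters $\psi$ of $\mathfrak o$ with conductor $\mathfrak p^j$. For each of them, squaring the Gauss sum gives
$$|\mathbb E\,\psi(F)|^2\le\operatorname{Prob}_{y\in K}\bigl(B(y,K)\subset\mathfrak p^j\bigr)\le q^{-jn_0-(j-1)n_1}.$$
Together they contribute at most $(q-1)q^{1-j-n_0/2}$ to the Fourier series of the density. Sum over $j\ge1$, or over $j\ge2$ in the equidistributed case. ∎

From now on, $P\subset\mathbb H^n$ is an arithmetic Coxeter polytope with $n\ge4$, group $\Gamma$ and ground field $k\ne\mathbb Q$. Then $P$ is compact, and $\Gamma$ preserves a lattice in a space $(V,Q)$ as in Section 4 [V1]. A *root* is a nonzero vector of $V$ normal to a mirror of $\Gamma$. Its norm $Q(v)$ is totally positive.

The following construction is a version of the lattice reductions of Watson and of Bruhat–Tits. Choose $L=L_{\mathfrak p}$ maximal among the $\Gamma$-invariant integral lattices in $V_{\mathfrak p}$. For almost all $\mathfrak p$ we take the completion of the global lattice. Put
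$$M=\operatorname{rad}(L,Q),\qquad Q'=Q/\varpi.$$
The lattice $\varpi^{-1}\operatorname{rad}(M,Q')$ is invariant and $Q$-integral, and it contains $L$. Hence $\operatorname{rad}(M,Q')=\varpi L$. Thus $(L,Q)$ and $(M,Q')$ play symmetric roles.

The *type* of $\mathfrak p$ is $(r,s)=(\dim L/M,\ \dim M/\varpi L)$, so $r+s=N\ge5$. Call $\mathfrak p$ *mixed* if $rs\ne0$. Put $b_0=0$, and for $j\ge1$ put
$$b_j=1+q^{-\lfloor j/2\rfloor}\quad(q\text{ odd}),\qquad b_j=1+q^{-\lceil j/2\rceil}\quad(q\text{ even}).$$
Let $\kappa=|2|^{1/2}$ if $N$ is odd, and $\kappa=1$ otherwise.

**Lemma 4.**

(a) *If a root $v$ is primitive in $L$, then either $Q(v)$ is a unit, or $v\in M$ and $Q'(v)$ is a unit.*

(b) *For every unit $t$,*
$$\alpha(L,t)\le\kappa\,b_rq^{-s/2},\qquad\alpha(M,\varpi t)\le\kappa\,b_sq^{-r/2}.$$

*Proof.* (a) The reflection in $v$ preserves $L$, so $B(v,L)\subset Q(v)\mathfrak o$. If $Q(v)$ is not a unit, then $v\in M$. Now $v$ is primitive in $M$ and lies outside $\varpi L=\operatorname{rad}(M,Q')$. The same argument shows that $Q'(v)$ is a unit.

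(b) By symmetry it suffices to prove the first inequality. Since $B(M,L)\subset\mathfrak p$, we have $|\det L|\le q^{-s}$. For odd $q$, apply (3). The case $r=0$ is trivial.

Let $q$ be even. Splitting off modular summands gives $L=L_0\perp M_0\perp L''$. Here $B$ is unimodular on $L_0$, of rank $2\lfloor r/2\rfloor$, and $B/\varpi$ is unimodular on $M_0\subset M$, of rank $2\lfloor s/2\rfloor$. If $N$ is odd, then $L''=\mathfrak oe$ has determinant $2Q(e)$, and $e\in M$ when $s$ is odd. Thus $|\det L|^{1/2}\le\kappa q^{-s/2}$ in all cases.

It remains to show that $\beta(L,t)\le b_r$. For even $r$ this is (3). For odd $r$, the equation $Q=t$ has $q^{r-1}$ solutions in $L/M$. Exactly one of them, say $e+M$, is in the kernel of $B$. By Hensel's lemma the others contribute $1-q^{1-r}$ in total.

On the remaining coset, apply Lemma 3 to $(Q(e+y)-Q(e))/\varpi$ for $y\in M$, using the form $Q'$ and the summand $M_0\perp\varpi L_0$. This coset contributes at most $q^{1-r}(1+q^{1-\lfloor s/2\rfloor})$. Since $(r-1)/2+\lfloor s/2\rfloor\ge2$, we get
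$$\beta(L,t)\le1+q^{2-r-\lfloor s/2\rfloor}\le b_r.\qquad∎$$

Define
$$\mu_{\mathfrak p}=b_rq^{-s/2}+b_sq^{-r/2},\qquad w(q)=(1+q^{-2})q^{-1/2}+2q^{-2}.$$
Put $z(2)=1.26$, and $z(q)=1+q^{-2}$ for $q\ge3$. Then
$$\mu_{\mathfrak p}\le z(q)\ \text{ always},\qquad\mu_{\mathfrak p}\le w(q)<1\ \text{ if $\mathfrak p$ is mixed and }q\ge3.\tag{4}$$
To check this, assume $r\ge s$. The case $s=0$ is immediate, as is the case $s=1$, $q\ge3$. If $s\ge2$ and $q\ge3$, then $\mu_{\mathfrak p}\le(1+q^{-1})(q^{-1}+q^{-3/2})\le w(q)$. For $q=2$, the definition gives $\mu_{\mathfrak p}<1.259$ if $s=1$ and $\mu_{\mathfrak p}<1.16$ if $s\ge2$.

## 6. The main inequality and Theorem C

Let $\rho$ and $\rho^+$ be the $2$-ranks of the class group and the narrow class group of $k$. Let $\Sigma\subset k^*/k^{*2}$ consist of the classes with even valuation at every finite prime. It has order $2^{d+\rho}$. The exact sequence
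$$\Sigma\to\{\pm1\}^d\to\mathrm{Cl}^+/(\mathrm{Cl}^+)^2\to\mathrm{Cl}/\mathrm{Cl}^2\to1$$
shows that its totally positive subgroup $\Sigma^+$ has order $2^{\rho^+}$. So at most $2^{\rho^+}$ totally positive square classes have any prescribed parities of valuations.

Choose a representative $t$ of each square class of root norms. Every mirror then has exactly two roots $\pm v$ whose norm is a chosen representative. By Lemma 4(a), these lie in $\varpi^jL$ if $\operatorname{ord}_{\mathfrak p}t=2j$, and in $\varpi^jM$ if $\operatorname{ord}_{\mathfrak p}t=2j+1$.

The ratio $A/\mathrm{Vol}$ is twice the density of the mirrors. Summing Proposition 2 over $t$ and using Lemma 4(b) gives
$$n-1<\frac A{\mathrm{Vol}}\le\frac{\omega_{n-1}}{\omega_n}\,c_n^d\,D^{-n/2}\,2^{\rho^+}\prod_{\mathfrak p}\mu_{\mathfrak p},\qquad c_n=2^{\lfloor(n-1)/2\rfloor}\omega_n.\tag{5}$$
If all root norms have even valuation at $\mathfrak p$, then $\mu_{\mathfrak p}$ may be replaced in (5) by $b_rq^{-s/2}$.

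Put $\delta=D^{1/d}$ and
$$X=c_4^d\,D^{-2}\,2^{\rho^+}\prod_{\mathfrak p}\mu_{\mathfrak p},\qquad c_4=\frac{16\pi^2}3.$$
By (4) and the identity $\prod_p(1+p^{-2})=15/\pi^2$,
$$X\le80.64^d\,2^{\rho^+}D^{-2}.\tag{6}$$

**Lemma 5.** *Suppose $\delta\ge5.6$. Then $X>4$. If $n\ge5$, then $X>4.7$. If $n\ge6$, then $X>16$.*

*Proof.* Inequality (5) says that
$$X>\tau_n\bigl(c_4\delta^{(n-4)/2}/c_n\bigr)^d,\qquad\tau_n=(n-1)\omega_n/\omega_{n-1}.$$
We have $\tau_4=4$, $\tau_5=3\pi/2$ and $\tau_{n+2}/\tau_n=n/(n-1)$. Also $c_5/c_4=3\pi/4<\sqrt\delta$ and $c_{n+2}/c_n=4\pi/(n+1)<\delta/2$. Since $d\ge2$, the claims follow. ∎

**Proof of Theorem C.** We use three known results.

* $\rho^+\le\rho+d/2$ (Armitage–Fröhlich [AF]).
* A totally real field has root discriminant greater than $11$ if its degree is at least $7$, and greater than $14$ if its degree is at least $10$ (Voight [Vo]).
* A totally real field of degree $j$ has root discriminant at least $60.1\,e^{-254/j}$ (Odlyzko [Od]).

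Suppose $d\ge7$, so that $\delta>11$. Since $80.64\sqrt2<115$, Lemma 5 and (6) give
$$2^\rho>4(\delta^2/115)^d.\tag{7}$$
The Hilbert class field of $k$ is totally real, has root discriminant $\delta$, and has degree at least $2^\rho d>28$. Hence $\delta>14$. Now (7) gives $2^\rho\ge256$. So the Hilbert class field has degree at least $1792$, and $\delta>52$.

On the other hand, the Minkowski bound of $k$ is $d!\,d^{-d}\sqrt D\le2^{-d}\sqrt D$. There are at most $T^2\zeta_k(2)$ integral ideals of norm at most $T$. Therefore
$$2^\rho\le4^{-d}D\,\zeta(2)^d<(0.42\,\delta)^d.$$
With (7), this gives $\delta<48.3$, a contradiction. ∎

## 7. Completion of the proof of Theorem B

Suppose that an arithmetic Coxeter polytope $P\subset\mathbb H^n$, $n\ge4$, has an angle $\pi/m$ with $\varphi(m)\ge8$. Its ground field $k$ contains $k_m=\mathbb Q(\cos(2\pi/m))$, which has degree at least four. Theorem C forces $k=k_m$. Since $k_j=k_{2j}$ for odd $j$, we have $k=k_f$ with
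$$f\in\{16,20,22,24,26,28,30,36,42\}.$$
We exclude each field in turn. All of them have $\delta>5.6$.

### Step 1. All fields except $k_{20}$ and $k_{30}$

Each of these cyclotomic fields $\mathbb Q(\zeta_f)$ has class number one [Wa, Theorem 11.1], so it contains the narrow Hilbert class field of $k_f$. Hence $k_f$ has class number one and $\rho^+\le1$. For $f=16$ and $22$, the extension $\mathbb Q(\zeta_f)/k_f$ ramifies at a finite prime, so $\rho^+=0$.

For $f=26,28,36,42$ we have $d=6$ and $D=371293,\ 1075648,\ 1259712,\ 453789$ respectively. Then (6) gives $X<3.99$, contradicting Lemma 5.

A prime not dividing $f$ has norm congruent to $\pm1$ modulo $f$, and there are at most $d$ primes of each norm. Thus
$$\prod_{\mathfrak p\nmid f}z(q)\le\exp\Bigl(d\sum_{j\ge1}\bigl((jf-1)^{-2}+(jf+1)^{-2}\bigr)\Bigr)\le e^{3.4d/f^2}.\tag{8}$$
Replacing every $\mu_{\mathfrak p}$ by $z(q)$ gives the following bounds.

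| $f$ | $d$ | $D$ | Norms of the primes dividing $f$ | Bound for $X$ |
|---|---|---|---|---|
| 22 | 5 | 14641 | 32, 11 | 2 |
| 16 | 4 | 2048 | 2 | 2.5 |
| 24 | 4 | 2304 | 2, 9 | 3.8 |
| 20 | 4 | 2000 | 4, 5 | 4.4 |
| 30 | 4 | 1125 | 16, 9, 5 | 13.02 |

Lemma 5 leaves only $k_{20}$ with $n=4$, and $k_{30}$ with $n=4$ or $5$. For these fields, each mixed prime improves the bound by a factor $w(q)$. The function $w$ is decreasing, and
$$w(4)<0.66,\quad w(5)<0.55,\quad w(9)<0.37,\quad w(16)<0.26.\tag{9}$$

### Step 2. A mixed prime exists

We use a standard fact about Hilbert symbols.

**(H)** If $K$ is integral of rank $2j$ and $B$ is unimodular on $K$, then $(-1,(-1)^j\det K)_{\mathfrak p}=1$. Indeed, adjoining a square root of $(-1)^j\det K$ gives an unramified extension.

Let $k=k_{30}$ and $n=5$. The number $-\det V$ is negative at exactly three real places. By reciprocity, $(-1,-\det V)_{\mathfrak p}=-1$ at some finite prime. By (H), this prime is mixed. Its norm is at least $16$, because $-1$ is a square in $\mathbb F_5$ and $\mathbb F_9$. Then $X<13.02\cdot0.26<4$, a contradiction.

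Now let $n=4$. Choose roots $v_1,v_2$ whose mirrors meet at angle $\pi/j$, where $j=20$ for $k_{20}$ and $j=15$ for $k_{30}$. Their Gram determinant is $4\sin^2(\pi/j)\,Q(v_1)Q(v_2)$. The number $4\sin^2(\pi/j)$ is a unit, since $j$ is not a prime power.

Their orthogonal complement $T$ is ternary and is anisotropic at exactly three real places. By reciprocity, $T$ is anisotropic at some finite prime $\mathfrak p_0$.

This prime is mixed. Otherwise we may assume by symmetry that its type is $(5,0)$. By Lemma 4(a), multiples of $v_1,v_2$ span a unimodular summand of $L$. Its complement is a ternary lattice with $r=3$. The reduction of that lattice has a nontrivial zero, which is smooth and lifts by Hensel's lemma. This contradicts anisotropy.

For $k_{20}$ we now get $X<4.4\cdot0.66<4$. Only the case $k=k_{30}$, $n=4$ remains.

### Step 3. Local structure in the last case

Let $H$ be any mirror. Scale $Q$ so that $H$ has a root $v_0$ with $Q(v_0)=1$, and then choose the lattices $L_{\mathfrak p}$.

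By Step 2, (9) and $X>4$, there is exactly one mixed prime $\mathfrak p_0$, and its norm $q_0$ is $5$ or $9$. Since $Q(v_0)=1$, every other prime has type $(5,0)$. All root norms therefore have even valuation away from $\mathfrak p_0$.

The extension $k(\sqrt{-3})=\mathbb Q(\zeta_{15})$ is unramified at all finite primes of $k$, and $\mathfrak p_0$ is inert in it. Reciprocity for $(Q(v),-3)$ shows that root norms have even valuation at $\mathfrak p_0$ too.

The ideal $(3)$ is the square of a principal ideal. Dividing $3$ by the square of a generator gives a totally positive unit $u$. It is a nonsquare at $\mathfrak p_0$, because there $-1$ is a square and $-3$ is not. Thus $\Sigma^+=\{1,u\}$. Every root can be scaled to have norm $1$ or $u$, and it then lies in every $L_{\mathfrak p}$.

In (5) we may now replace $\mu_{\mathfrak p_0}$ by $b_rq_0^{-s/2}$. If $s\ge2$, this is at most $0.24$, which gives the contradiction $A/\mathrm{Vol}<3$. So $\mathfrak p_0$ has type $(4,1)$, and
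$$\frac A{\mathrm{Vol}}\le\frac34\cdot\frac{13.02}{\sqrt{q_0}}<4.37.$$
By Lemma 1,
$$S/A>2+3/4.37>2.68.\tag{10}$$
We finish by proving that $S/A<2.67$.

### Step 4. Counting intersections of mirrors

For a plane $R$ in which mirrors meet, let $m_R$ be the number of mirrors containing it. Let $E(H)$ be the density of these planes in $H\cong\mathbb H^3$, with $R$ given weight $1-1/m_R$.

Take a torsion-free subgroup $\Lambda\subset\Gamma$ of finite index $I$. The exterior angles of the $2m_R$ chambers around $R$ add up to $2\pi(m_R-1)$. Sharing this equally among the $m_R$ mirrors gives
$$IA=2\sum_{H\bmod\Lambda}\operatorname{vol}(\Lambda_H\backslash H),\qquad IS=2\pi\sum_{H\bmod\Lambda}E(H)\operatorname{vol}(\Lambda_H\backslash H).$$
It therefore suffices to prove $\pi E(H)<2.67$ for the arbitrary mirror $H$ of Step 3.

Since $\cos(2\pi/m_R)\in k$, either $m_R$ divides $30$ or $m_R=4$. The latter would give two root norms with product in $2k^{*2}$. This is impossible, because $2$ is unramified in $k$ and root norms have even valuations. Hence
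$$1-\frac1{m_R}\le\sum_{\ell\in\{2,3,5\},\ \ell\mid m_R}\Bigl(1-\frac1\ell\Bigr).$$

Put $W=v_0^\perp$ and $\eta=2\cos(\pi/\ell)$. If $R\subset H$ and $\ell\mid m_R$, there are two roots $v$ normal to $R$ with
$$B(v,v_0)=\eta,\qquad Q(v)=t.$$
Here $t=1$ for $\ell=3,5$, and $t\in\{1,u\}$ for $\ell=2$. Their projections to $W$ have norm $t'=t-\eta^2/4$. These projections lie in the projection $C_{\mathfrak p}$ of $\{x\in L_{\mathfrak p}:B(x,v_0)=\eta\}$, which is a coset of $K_{\mathfrak p}=L_{\mathfrak p}\cap W_{\mathfrak p}$.

Apply Proposition 2 to $W$. Each plane is counted twice, and $\omega_2/\omega_3=2/\pi$. So
$$\pi E(H)\le\frac{(4\pi^2)^4}{1125^{3/2}}\sum_{\ell,t}\Bigl(1-\frac1\ell\Bigr)N_{k/\mathbb Q}(t')\prod_{\mathfrak p}|\det K_{\mathfrak p}|^{1/2}\beta_{\mathfrak p},\tag{11}$$
where $\beta_{\mathfrak p}=\beta(C_{\mathfrak p},t')$. We now bound the local factors.

*Odd primes.* Here $L=\mathfrak ov_0\perp K$ and $C=K$. The number $t'$ is a unit, except that it has valuation two at the prime over $\ell$ when $\ell=3$ or $5$.

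If $\mathfrak p\ne\mathfrak p_0$, then $K$ is unimodular of rank four. By (3) and Lemma 3, we have $\beta_{\mathfrak p}\le1+q^{-2}$ when $t'$ is a unit, and $\beta_{\mathfrak p}\le1+q^{-1}$ otherwise.

At $\mathfrak p_0$, the lattice $K$ is the orthogonal sum of a unimodular ternary lattice and a line whose norm has valuation one. So $|\det K|^{1/2}=q_0^{-1/2}$. For a unit $t'$, formula (3) gives $\beta_{\mathfrak p_0}=1\pm q_0^{-1}$, with opposite signs for $t'=1$ and $t'=u$.

Suppose instead that $t'$ has valuation two at $\mathfrak p_0$. The $q_0^2-1$ nonzero isotropic vectors of the ternary reduction contribute $1-q_0^{-2}$. All other solutions lie in $\varpi K$ and contribute $q_0^{-2}(1\pm q_0^{-1})$. Thus $\beta_{\mathfrak p_0}\le1+q_0^{-3}$.

*The prime $(2)$, of norm $16$.* Here $\det L$ is twice a unit. We claim that $B(v_0,L)=\mathfrak o$.

Otherwise $L=\mathfrak ov_0\perp K$ with $K$ unimodular. By (H), we would have $(-1,\det W)_{\mathfrak p}=1$ at every finite $\mathfrak p\ne\mathfrak p_0$. The same holds at $\mathfrak p_0$, where $-1$ is a square. But $\det W$ is negative at exactly one real place, contradicting reciprocity.

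So $L/(\mathfrak ov_0\perp K)\cong\mathfrak o/2\mathfrak o$, and $\det K$ is four times a unit. Hence $|\det K|^{1/2}=1/16$.

The space $K/2K$ is a hyperplane in $L/2L$ containing the kernel of $B$, so $B$ has rank two on it. Thus $K$ satisfies the hypothesis of Lemma 3 with $n_0=n_1=2$. Let $e\in K$ represent a generator of that kernel. Then $Q(e)$ is a unit, and
$$Q(x+ae)\equiv Q(x)+a^2Q(e)\pmod2\qquad(x\in L,\ a\in\mathfrak o).$$
So $Q$ is equidistributed modulo $2$ on every coset of $K$ in $L$. Lemma 3 gives $\beta_{(2)}\le17/16$.

*The total.* By (8), the determinants and the primes not dividing $15$ give the following common factor in (11):
$$\frac{(4\pi^2)^4}{1125^{3/2}}\cdot\frac1{16\sqrt{q_0}}\cdot\frac{17}{16}\cdot e^{13.6/900}<\frac{4.34}{\sqrt{q_0}}.$$
The last two columns below bound the product of the $\beta_{\mathfrak p}$ at the primes over $3$ and $5$. The first row is summed over $t=1,u$.

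| $\ell$ | $1-1/\ell$ | $N_{k/\mathbb Q}(t')$ | $q_0=5$ | $q_0=9$ |
|---|---|---|---|---|
| 2 | $\frac12$ | $1$ | $2\cdot\frac{82}{81}$ | $2\cdot\frac{26}{25}$ |
| 3 | $\frac23$ | $\frac{81}{256}$ | $\frac{10}9\cdot\frac65$ | $\frac{730}{729}\cdot\frac{26}{25}$ |
| 5 | $\frac45$ | $\frac{25}{256}$ | $\frac{82}{81}\cdot\frac{126}{125}$ | $\frac{10}9\cdot\frac65$ |

The weighted sum is less than $1.374$ for $q_0=5$, and less than $1.364$ for $q_0=9$. In both cases
$$\pi E(H)<\frac{4.34\cdot1.374}{\sqrt5}<2.67.$$
This contradicts (10) and completes the proof of Theorem B. ∎
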